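\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb}
\def\RR{\mathbb R}
\def\EE{\mathbb E}
\def\cA{\mathcal A}
\def\cM{\mathcal M}
\def\Var{\operatorname{Var}}
\def\Cov{\operatorname{Cov}}
\def\tr{\operatorname{Tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Maximal Inequalities and Triangular Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Hardy--Littlewood maximal operator of any centered convex body in $\RR^n$ is bounded on $L^p$, uniformly in the body and the dimension, for all $p>16/11$. This goes below the exponent $3/2$ obtained by Bourgain and Carbery in 1986. The main step is a Poincar\'e-type inequality for log-concave measures, proved with a dual Bochner inequality in a larger space that carries an additional symmetry.
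\end{abstract}

\section{Introduction}

Stein \cite{St} discovered that the $L^p$ bounds for the maximal function over Euclidean balls do not deteriorate as the dimension grows, for any $p>1$. The ball may be replaced by any convex body $K\subset\RR^n$ with barycenter at the origin. Set
$$ \cM_Kf(x)=\sup_{r>0}\frac1{Vol_n(K)}\int_K|f(x+ry)|\,dy . $$
The problem is to determine the exponents $p$ for which
\begin{equation}\label{max}
\|\cM_Kf\|_p\le C_p\|f\|_p ,
\end{equation}
with a constant that depends on $p$ alone. For centrally symmetric $K$, Bourgain \cite{B1} proved (\ref{max}) for $p\ge2$. Bourgain \cite{B2} and Carbery \cite{Ca} then extended it to $p>3/2$. Smaller exponents were reached for special bodies: the whole range $p>1$ is due to M\"uller \cite{Mu} for the unit balls of $\ell_q^n$ with fixed $q<\infty$, and to Bourgain \cite{B3} for the cube. To our knowledge, it has remained open whether (\ref{max}) holds for all symmetric convex bodies with even one exponent $p\le3/2$. See Deleaval, Gu\'edon and Maurey \cite{DGM} for a survey.

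\medskip We answer this question in the affirmative. A random vector is \emph{log-concave} if it has a log-concave density, and \emph{isotropic} if it has mean zero and identity covariance.

\begin{theorem}\label{thm_max}
For every $p>16/11$ there is $C_p>0$ with the following property. Let $n\ge1$, let $X$ be a log-concave random vector in $\RR^n$ with mean zero, and put $\cM f(x)=\sup_{r>0}\EE|f(x+rX)|$. Then
$$ \|\cM f\|_p\le C_p\|f\|_p\qquad(f\in L^p(\RR^n)). $$
In particular, (\ref{max}) holds for $p>16/11$ and all convex bodies with barycenter at the origin.
\end{theorem}

The range $1<p\le16/11$ is not settled here.

\medskip The exponent $3/2$ arises as follows. For isotropic $X$, the part of the averaging operator at frequency $1/s$ has norm $O(s)$ on $L^2$ and $O(1)$ on $L^1$, while the supremum over the radius costs a factor $s^{-1/p}$. We gain a power of $s$ arbitrarily close to $L^1$. The gain comes from the next theorem. From now on $Z$ is a standard gaussian vector, independent of $X$.

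\begin{theorem}\label{thm_coup}
Let $X$ be an isotropic, log-concave random vector in $\RR^n$ and let $0<s\le1$. Then $X$ may be coupled with a random vector $X'$, distributed as $X+sZ$, so that
$$ \EE\,|\langle X'-X,\theta\rangle|\le Cs^{7/6}\qquad\text{for every unit vector }\theta . $$
\end{theorem}

The obvious coupling gives the order $s$. By duality, Theorem \ref{thm_coup} follows from a Poincar\'e-type inequality whose constant is uniform over all Euclidean structures. Write $g_s(x)=\EE g(x+sZ)$.

\begin{theorem}\label{thm_poinc}
Let $X$ and $s$ be as in Theorem \ref{thm_coup}. For any positive-definite matrix $B$ and any Lipschitz function $g:\RR^n\to\RR$,
$$ |\EE\,\triangle g_s(X)|^2\le Cs^{-5/3}\,\tr(B)\cdot\EE\,\big|B^{-1/2}\nabla g(X+sZ)\big|^2 . $$
\end{theorem}

Our proof has some resemblance to a method of Klartag \cite{K}. He obtains Poincar\'e-type inequalities for a measure without symmetries by presenting it as the image of a measure in higher dimension that does have symmetries, and by applying a dual Bochner inequality there. His symmetry is a torus action, supplied by a moment map. Ours exchanges a block of coordinates with an independent copy, and it is supplied by a triangular map in the sense of Knothe \cite{Kn}. The dual Bochner inequality bounds the motion that this exchange forces on the remaining coordinates. We also condition on a gaussian observation in order to gain convexity, as in Eldan's stochastic localization \cite{E}. The passage to the maximal function uses ideas of Carbery \cite{Ca} and M\"uller \cite{Mu}.

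\medskip We rely on one recent result, the solution of the Kannan--Lov\'asz--Simonovits conjecture. See the preprints of Bizeul, Klartag and Lehec \cite[Theorem 1.1]{BKL} and of Balasubramanian and Kasiviswanathan \cite{BK}. It states that there is a universal constant $C_0$ such that, for any isotropic, log-concave $X$ and any locally Lipschitz $f$ with $\EE f(X)^2<\infty$,
\begin{equation}\label{kls}
\Var f(X)\le C_0\,\EE|\nabla f(X)|^2 .
\end{equation}
It is used only in Lemma \ref{lem_mean}.

\medskip Section \ref{sec2} collects facts on gaussian smoothing, and Section \ref{sec3} contains the main estimate. Theorems \ref{thm_poinc} and \ref{thm_coup} are proved in Section \ref{sec4}, and Theorem \ref{thm_max} in Section \ref{sec5}. Section \ref{sec6} discusses the limit of the method. The letters $C,c$ denote positive universal constants, and subscripts indicate dependence on parameters. No constant depends on $n$.

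\section{Gaussian Smoothing}\label{sec2}

For a smooth convex function $\Phi$ we write
$$ D_\Phi(y',y)=\Phi(y')-\Phi(y)-\langle\nabla\Phi(y),y'-y\rangle . $$
This is non-negative and convex in $y'$. We often use Bessel's inequality in the following form: for random vectors $\eta$ and $\zeta$,
\begin{equation}\label{bessel}
\EE\,\zeta\otimes\zeta\le I\quad\Longrightarrow\quad\|\EE\,\eta\otimes\zeta\|_{HS}^2\le\EE|\eta|^2 .
\end{equation}

In this section $X$ is log-concave, $\Gamma$ is a positive-definite diagonal matrix, and $Y=X+\Gamma^{1/2}Z$. The density of $Y$ is $e^{-U}$, where $U$ is smooth and convex. Let $\nu_y$ be the law of $X$ given $Y=y$, and let $a(y)$ be its mean. Differentiating the density of $Y$ gives
\begin{equation}\label{tweedie}
a(y)=y-\Gamma\nabla U(y),\qquad \Cov(\nu_y)=\Gamma-\Gamma\,\nabla^2U(y)\,\Gamma .
\end{equation}
Denote
$$ H(y)=\Gamma^{1/2}\nabla^2U(y)\Gamma^{1/2},\qquad J=\EE\nabla^2U(Y)=\EE\,\nabla U(Y)\otimes\nabla U(Y). $$
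Then $0\le H\le I$, and $J$ is the Fisher information matrix of $Y$. The measure $\nu_y$ is a log-concave perturbation of a gaussian with covariance $\Gamma$. It therefore satisfies the Brascamp--Lieb inequality \cite{BL},
\begin{equation}\label{bl}
\Var_{\nu_y}(f)\le\int|\Gamma^{1/2}\nabla f|^2d\nu_y .
\end{equation}
When $\Gamma=I$ it also satisfies Talagrand's inequality $W_2^2(\nu,\nu_y)\le2\operatorname{Ent}(\nu|\nu_y)$, see \cite{T,CE}. Here $W_2$ is the quadratic transportation distance and $\operatorname{Ent}$ is relative entropy.

\begin{lemma}\label{lem_harnack}
For any $y,y'\in\RR^n$,
$$ \big|\Gamma^{1/2}(\nabla U(y')-\nabla U(y))\big|^2\le2D_U(y',y),\qquad \|H(y')-H(y)\|_{HS}^2\le8D_U(y',y). $$
\end{lemma}

\emph{Proof:} After a linear change of variables, $\Gamma=I$. The convex function $D_U(\cdot,y)$ is non-negative and its Hessian is at most $I$. Evaluating it at $y'-(\nabla U(y')-\nabla U(y))$ gives the first inequality.

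Put $v=y'-y$. The measures $\nu_y$ form an exponential family whose log-Laplace transform is $|y|^2/2-U(y)$, up to a constant. Hence $\operatorname{Ent}(\nu_{y'}|\nu_y)=|v|^2/2-D_U(y,y')$. By Talagrand's inequality there is a coupling $(\eta,\eta')$ of $\nu_y$ and $\nu_{y'}$ with
$$ \EE|\eta'-\eta|^2\le|v|^2-2D_U(y,y'). $$
From (\ref{tweedie}), $\EE\langle\eta'-\eta,v\rangle=|v|^2-D_U(y',y)-D_U(y,y')$. Consequently
$$ \EE|\eta'-\eta-v|^2\le2D_U(y',y). $$
The centered vectors $\zeta=\eta-\EE\eta$ and $\zeta'=\eta'-\EE\eta'$ thus satisfy $\EE|\zeta'-\zeta|^2\le2D_U(y',y)$. Their covariances are $I-H(y)$ and $I-H(y')$, both at most $I$. Now apply (\ref{bessel}) to the two terms in
$$ H(y)-H(y')=\EE(\zeta'-\zeta)\otimes\zeta'+\EE\,\zeta\otimes(\zeta'-\zeta). $$
\hfill$\square$

\begin{lemma}\label{lem_dir}
Let $h$ be a bounded, smooth function with bounded gradient. Then, for each $i$,
$$ |\EE\,\partial_ih(X)|\le\sqrt{J_{ii}}\left(\sqrt{\EE h(X)^2}+\sqrt{\EE|\Gamma^{1/2}\nabla h(X)|^2}\right). $$
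\end{lemma}

\emph{Proof:} By (\ref{bl}), the quadratic form
$$ \mathcal Q(f)=\EE|\Gamma^{1/2}\nabla f(X)|^2-\EE\Var(f(X)|Y) $$
is non-negative. From (\ref{tweedie}), its value on the coordinate function $x_i$ is $\Gamma_{ii}^2J_{ii}$. The Cauchy--Schwarz inequality for $\mathcal Q$ yields
$$ \big|\Gamma_{ii}\EE\,\partial_ih(X)-\EE\Cov(X_i,h(X)|Y)\big|\le\Gamma_{ii}\sqrt{J_{ii}}\sqrt{\EE|\Gamma^{1/2}\nabla h(X)|^2}. $$
Since $Y-X$ is centered and independent of $X$,
$$ \EE\Cov(X_i,h(X)|Y)=\EE\,h(X)(Y_i-a_i(Y))=\Gamma_{ii}\,\EE\,h(X)\,\partial_iU(Y). $$
The last expression is at most $\Gamma_{ii}\sqrt{J_{ii}\,\EE h(X)^2}$ in absolute value. \hfill$\square$

\medskip Finally, let $\Gamma=t\Gamma_0$ depend on $t>0$. We recall the classical formula
\begin{equation}\label{dJ}
\frac{d}{dt}J_{ii}=-\EE\big|\Gamma_0^{1/2}\nabla^2U(Y)e_i\big|^2 .
\end{equation}
To verify it, differentiate the equation $2\partial_tU=\tr(\Gamma_0\nabla^2U)-|\Gamma_0^{1/2}\nabla U|^2$ twice in $y_i$ and integrate by parts against $e^{-U}$. There are no boundary terms. Indeed, the derivatives of $U$ of order three and higher are multiples of cumulants of $\nu_y$, and so they are bounded in $y$.

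\section{Exchanging a Block of Coordinates}\label{sec3}

In this section $X$ is isotropic and log-concave. Fix integers $1\le d\le m\le n$, and write $y=(y^1,y^2)\in\RR^m\times\RR^{n-m}$. Fix $\rho\ge1$ and $\delta>0$ with $\delta^2\rho\le1$. We use the notation of Section \ref{sec2} with
\begin{equation}\label{gamma}
\Gamma=\delta^2\begin{pmatrix}I_m&0\\0&\rho I_{n-m}\end{pmatrix}.
\end{equation}
The second block thus receives more noise than the first. When $m=n$, all references to the second block should be omitted. Our goal is the following bound, in which $n$ does not appear.

\begin{proposition}\label{prop_main}
$\displaystyle\ \sum_{i=1}^d\EE|H(Y)e_i|^2\le C\Big(\delta m+\frac d{\sqrt\rho}\Big).$
\end{proposition}

We begin with a form of the above-the-tangent inequality of transportation theory, see \cite{T,CE}.

\begin{lemma}\label{lem_tri}
Let $\Phi$ be a smooth, convex function on $\RR^n$ with bounded Hessian, and let $\eta$ have density $e^{-\Phi}$. Let $0\le\ell\le n$, and let $T:\RR^n\to\RR^n$ be a $C^1$ map such that $T_k$ depends only on $y_1,\ldots,y_k$. Assume that $T_k$ is constant for $k\le\ell$, and that $\partial_kT_k>0$ for $k>\ell$. Put $L=\sum_{k>\ell}\log\partial_kT_k$. If $|T(\eta)|^2$ and $L(\eta)$ are integrable, then
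$$ \EE D_\Phi(T(\eta),\eta)\le\ell+\EE\big[\Phi(T(\eta))-\Phi(\eta)-L(\eta)\big]. $$
\end{lemma}

\emph{Proof:} For $0<\varepsilon<1$ the map $T^\varepsilon(y)=(1-\varepsilon)y+\varepsilon T(y)$ is triangular and one-to-one. By concavity of the logarithm,
$$ \log\det DT^\varepsilon\ge\ell\log(1-\varepsilon)+\varepsilon L . $$
Since $\int e^{-\Phi\circ T^\varepsilon}\det DT^\varepsilon\le1$, Jensen's inequality gives
$$ \EE[\Phi(T^\varepsilon(\eta))-\Phi(\eta)]\ge\ell\log(1-\varepsilon)+\varepsilon\,\EE L(\eta). $$
Divide by $\varepsilon$ and let $\varepsilon\to0$. We obtain $\EE\langle\nabla\Phi(\eta),T(\eta)-\eta\rangle\ge-\ell+\EE L(\eta)$, which is the assertion. \hfill$\square$

\medskip For $\ell=0$ and $T(y)=y+\lambda\xi(y)$, the second-order term in $\lambda$ comes from Bochner's formula
$$ \int\big(\operatorname{div}\xi-\langle\nabla\Phi,\xi\rangle\big)^2e^{-\Phi}=\int\big(\tr[(D\xi)^2]+\langle\nabla^2\Phi\,\xi,\xi\rangle\big)e^{-\Phi}, $$
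where $\tr[(D\xi)^2]\ge0$ because $D\xi$ is triangular.

\medskip We now construct the larger space. Put $\kappa=\rho^{-1/2}\le1$. Let $Z^1\in\RR^m$ and $Z^2\in\RR^{n-m}$ be standard gaussian vectors, independent of each other and of $Y$, and set
$$ W=Y^2+\kappa^{-1/2}Z^2 . $$
Given $W=w$, the vector $Y$ has density $e^{-U_w}$, where
$$ U_w(y)=U(y)+\frac\kappa2|y^2-w|^2+const. $$
For $k>m$, let $\Xi_k$ be the conditional distribution function of $Y_k$ given $(W,Y_1,\ldots,Y_{k-1})$, evaluated at $Y_k$. The vector $\Xi=(\Xi_k)_{k>m}$ is uniform in $(0,1)^{n-m}$ and independent of $(W,Y^1)$. We may write
$$ Y^2=F(W,Y^1,\Xi), $$
where $F$ is triangular in $\Xi$. The densities involved are smooth and positive, and they decay exponentially together with their derivatives. Hence all of these maps are $C^1$.

Let $\tilde Y^1$ have the same conditional law as $Y^1$ given $W$. We take it to be conditionally independent of $Y$ given $W$, and such that $Z^1$ is independent of $(Y,W,\tilde Y^1)$. Define
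$$ \tilde Y=\big(\tilde Y^1,F(W,\tilde Y^1,\Xi)\big). $$
The law of $(W,\Xi,Y^1,\tilde Y^1)$ is invariant under exchanging the last two entries. This is the additional symmetry. In particular, $(\tilde Y,W)$ and $(Y,W)$ have the same law.

\begin{lemma}\label{lem_cost}
$\ \EE D_U(\tilde Y,Y)\le m.$
\end{lemma}

\emph{Proof:} Condition on $W$ and $\tilde Y^1$. Then $Y$ has density $e^{-U_W}$, and $\tilde Y=T(Y)$ for a map $T$ as in Lemma \ref{lem_tri}, with $\ell=m$. Write $\pi(y^2|y^1,w)$ for the conditional density of the second block. By the change of variables formula,
$$ L(Y)=\log\pi(Y^2|Y^1,W)-\log\pi(\tilde Y^2|\tilde Y^1,W). $$
Both terms are integrable, since log-concave vectors have finite entropy. By the symmetry, $\EE L(Y)=0$ and $\EE U_W(\tilde Y)=\EE U_W(Y)$. Averaging the conclusion of Lemma \ref{lem_tri}, we get $\EE D_{U_W}(\tilde Y,Y)\le m$. It remains to note that $D_U\le D_{U_W}$. \hfill$\square$

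\medskip Next we make the exchange depend smoothly on a gaussian variable. Put $V=\tilde Y^1+Z^1$. Let $\pi_{w,v}$ be the law of $\tilde Y^1$ given $W=w$ and $V=v$, and define
$$ \tau(w,\xi,v)=\int\big(y^1,F(w,y^1,\xi)\big)\,d\pi_{w,v}(y^1). $$
The pair $(\tilde Y^1,V)$ is conditionally independent of $Y$ given $W$. Therefore
\begin{equation}\label{tau}
\tau(W,\Xi,V)=\EE(\tilde Y\,|\,Y,W,V).
\end{equation}
The density of $\pi_{w,v}$ is proportional to $e^{-|y^1-v|^2/2}$ times a log-concave density that does not depend on $v$. Hence, for almost all $(w,\xi)$, the map $v\mapsto\tau$ is smooth, with
$$ \frac{\partial\tau}{\partial v}=\binom AR,\qquad A=\Cov(\pi_{w,v}),\qquad R=\Cov_{\pi_{w,v}}\big(F(w,y^1,\xi),\,y^1\big). $$
The matrix $A$ depends only on $(w,v)$, and $0\le A\le I$ by the Brascamp--Lieb inequality. The matrix $R$ describes the motion of the second block. The next lemma is the dual Bochner inequality that controls it, one direction at a time.

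\begin{lemma}\label{lem_resp}
For any $\theta\in\RR^m$ we have $\EE|R(W,\Xi,V)\theta|^2\le|\theta|^2/\kappa$.
\end{lemma}

\emph{Proof:} Fix $w$ and $v$. Let $\eta$ have the density $e^{-\Phi}$, where
$$ \Phi(y)=U_w(y)+\frac12|y^1-v|^2+const. $$
Then $\eta=(\eta^1,F(w,\eta^1,\xi))$, where $\eta^1$ has law $\pi_{w,v}$, and $\xi$ is uniform and independent of $\eta^1$. Let $e^{-\Phi_\lambda}$ be the density obtained by replacing $v$ with $v+\lambda\theta$. It is the exponential tilt of $e^{-\Phi}$ by $\lambda\langle\theta,y^1\rangle$. The tilt does not change the conditional law of the second block given the first. Thus the increasing triangular map $T$ from $e^{-\Phi}$ to $e^{-\Phi_\lambda}$ satisfies
$$ T(\eta)=\big(T^1(\eta^1),F(w,T^1(\eta^1),\xi)\big), $$
where $T^1$ pushes $\pi_{w,v}$ forward to $\pi_{w,v+\lambda\theta}$.

Apply Lemma \ref{lem_tri} with $\ell=0$ and $L=\Phi_\lambda\circ T-\Phi$. As $\lambda\to0$,
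$$ \frac\kappa2\,\EE|T^2(\eta)-\eta^2|^2\le\EE D_\Phi(T(\eta),\eta)\le\operatorname{Ent}(e^{-\Phi_\lambda}|e^{-\Phi})=\frac{\lambda^2}2\langle A\theta,\theta\rangle+o(\lambda^2). $$
For almost every $\xi$, the conditional expectation of $T^2(\eta)-\eta^2$ given $\xi$ is $\lambda R(w,\xi,v)\theta+o(\lambda)$. Jensen's inequality and Fatou's lemma give
$$ \int|R(w,\xi,v)\theta|^2d\xi\le\langle A\theta,\theta\rangle/\kappa\le|\theta|^2/\kappa . $$
Since $\Xi$ is independent of $(W,V)$, the lemma follows. \hfill$\square$

\begin{lemma}\label{lem_mean}
Denote $\bar A=\EE(A(W,V)|Y)$ and $A_0=\EE A(W,V)$. Then $A_0\ge cI$, and
$$ \EE|(\bar A-A_0)\theta|^2\le C\kappa|\theta|^2\qquad(\theta\in\RR^m). $$
\end{lemma}

\emph{Proof:} The Poincar\'e constant of a sum of independent vectors is at most the sum of their Poincar\'e constants. Since $\Gamma\le I$, it follows from (\ref{kls}) that $Y$ has Poincar\'e constant at most $C_0+1$. Likewise $Y+Z'$ has constant at most $C_0+2$, where $Z'$ is an independent standard gaussian vector in $\RR^n$.

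Let $\theta$ be a unit vector in $\RR^m\times\{0\}$ and put $S=\Cov(Y|Y+Z')\le I$. The gradient of $y\mapsto\EE(\langle Y,\theta\rangle|Y+Z'=y)$ is $S\theta$. Therefore
$$ 1\le\Var\langle Y,\theta\rangle\le\EE\langle S\theta,\theta\rangle+(C_0+2)\EE|S\theta|^2\le(C_0+3)\,\EE\langle S\theta,\theta\rangle . $$
The triple $(\tilde Y,V,W)$ has the law of $(Y,\,Y^1+Z^1,\,Y^2+\kappa^{-1/2}Z^2)$. As $\kappa\le1$, the last two entries may be obtained from $Y+Z'$ by adding independent noise. This can only increase the expected conditional variance. Hence $\langle A_0\theta,\theta\rangle\ge\EE\langle S\theta,\theta\rangle\ge1/(C_0+3)$.

For the second assertion put $A_1(w)=\EE(A(W,V)|W=w)$, so that $0\le A_1\le I$. Then $\bar A\theta=\varphi(Y^2)$, where
$$ \varphi(y^2)=\EE A_1(y^2+\kappa^{-1/2}Z^2)\theta . $$
The derivative of $\varphi$ is $\sqrt\kappa\,\EE[A_1(y^2+\kappa^{-1/2}Z^2)\theta\otimes Z^2]$. By (\ref{bessel}), its squared Hilbert--Schmidt norm is at most $\kappa|\theta|^2$. Apply the Poincar\'e inequality for $Y$ to each coordinate of $\varphi$, and sum. \hfill$\square$

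\medskip\emph{Proof of Proposition \ref{prop_main}:} We move $Y$ a small part of the way towards $\tau$. Set
$$ Y^*=Y+\delta\big(\tau(W,\Xi,\tilde Y^1+Z^1)-Y\big). $$
By the convexity of $D_U(\cdot,Y)$, together with (\ref{tau}) and Lemma \ref{lem_cost},
\begin{equation}\label{small}
\EE D_U(Y^*,Y)\le\delta\,\EE D_U(\tilde Y,Y)\le\delta m .
\end{equation}
Consider the $n\times m$ matrix
$$ N=\EE\Big(\Gamma^{1/2}\big(\nabla U(Y^*)-\nabla U(Y)\big)\otimes Z^1\,\Big|\,Y\Big). $$
Since $Z^1$ is independent of $Y$, we may apply (\ref{bessel}) conditionally. With Lemma \ref{lem_harnack} and (\ref{small}) this gives $\EE\|N\|_{HS}^2\le2\delta m$.

Next, integrate by parts in $Z^1$, keeping $(Y,W,\tilde Y^1)$ fixed. This is legitimate, as $\nabla^2U$ and $A$ are bounded and $R$ is square-integrable. In view of (\ref{gamma}),
$$ N=\EE\left(H(Y^*)\binom A{\rho^{-1/2}R}\,\Big|\,Y\right). $$
Regard $A$ and $R$ as $n\times m$ matrices by adding zero rows. We arrive at the identity
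\begin{equation}\label{ident}
H(Y)\bar A=N'-\rho^{-1/2}\,\EE\big(H(Y^*)R\,|\,Y\big),
\end{equation}
where $N'=N+\EE\big((H(Y)-H(Y^*))A\,|\,Y\big)$. Since $\|A\|_{op}\le1$, Lemma \ref{lem_harnack} and (\ref{small}) show that $\EE\|N'\|_{HS}^2\le C\delta m$.

For $i\le d$ put $\theta_i=A_0^{-1}e_i$. These vectors are deterministic. By Lemma \ref{lem_mean} we have $|\theta_i|\le C$ and $\sum_i|N'\theta_i|^2\le C\|N'\|_{HS}^2$. From (\ref{ident}) and $\|H\|_{op}\le1$,
$$ |H(Y)e_i|=|H(Y)A_0\theta_i|\le|N'\theta_i|+\rho^{-1/2}\,\EE\big(|R\theta_i|\;\big|\,Y\big)+|(\bar A-A_0)\theta_i| . $$
Square, take expectations and sum over $i\le d$. Lemmas \ref{lem_resp} and \ref{lem_mean} yield
$$ \sum_{i=1}^d\EE|H(Y)e_i|^2\le C\Big(\delta m+\frac d{\kappa\rho}+\kappa d\Big). $$
Recalling that $\kappa=\rho^{-1/2}$ completes the proof. \hfill$\square$

\begin{corollary}\label{cor_fisher}
If $\delta\rho\le1$, then $\displaystyle\ \delta^2\sum_{i=1}^dJ_{ii}\le C\Big(\delta m+\frac d{\sqrt\rho}\Big).$
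\end{corollary}

\emph{Proof:} Keep $\rho$ fixed, and replace $\delta^2$ in (\ref{gamma}) by a parameter $t\in[\delta^2,1/\rho]$. For $i\le m$, the right-hand side of (\ref{dJ}) equals $-t^{-2}\EE|H(Y)e_i|^2$. At $t=1/\rho$ we have $J_{ii}\le\rho$. By Proposition \ref{prop_main}, at $t=\delta^2$,
$$ \sum_{i=1}^dJ_{ii}\le\rho d+C\int_{\delta^2}^{1/\rho}\Big(m\sqrt t+\frac d{\sqrt\rho}\Big)\frac{dt}{t^2}\le\rho d+C\Big(\frac m\delta+\frac d{\delta^2\sqrt\rho}\Big). $$
Finally, $\rho d\le m/\delta$. \hfill$\square$

\section{From Two Blocks to the Full Spectrum}\label{sec4}

We apply Corollary \ref{cor_fisher} once for each dyadic level of the spectrum of $B$.

\medskip\emph{Proof of Theorem \ref{thm_poinc}:} By rotating and scaling, we may assume that $B$ is diagonal, with entries $b_1\ge\ldots\ge b_n>0$ that sum to one. Denote
$$ \mathcal E=\EE|B^{-1/2}\nabla g(X+sZ)|^2,\qquad h_i=\partial_ig_s . $$
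We have $h_i(x)=\EE\,\partial_ig(x+sZ)$ and $s\nabla h_i(x)=\EE\,Z\,\partial_ig(x+sZ)$. Jensen's inequality and (\ref{bessel}) give
\begin{equation}\label{energy}
\sum_i\frac{\EE h_i(X)^2}{b_i}\le\mathcal E,\qquad s^2\sum_{i,j}\frac{\EE|\partial_jh_i(X)|^2}{b_i}\le\mathcal E .
\end{equation}

Set $\delta=s$ and $\rho=s^{-2/3}$, so that $\delta\rho\le1$. For $k\ge0$ let $I_k$ be the set of all $i$ with $2^{-k-1}<b_i\le2^{-k}$, and let
$$ d_k=\#\{i\,;\,b_i>2^{-k-1}\},\qquad m_k=\#\{i\,;\,b_i>2^{-k-1}/\rho\}. $$
Interchanging the order of summation, we see that
$$ \sum_k2^{-k}d_k\le4,\qquad\sum_k2^{-k}m_k\le4\rho . $$
For $i\in I_k$, let $\Gamma^{(i)}$ be the matrix (\ref{gamma}) with $m=m_k$, and let $J^{(i)}$ be the corresponding Fisher information matrix. These depend only on $k$. By Corollary \ref{cor_fisher},
\begin{equation}\label{weighted}
\sum_ib_iJ^{(i)}_{ii}\le\frac C{s^2}\sum_k2^{-k}\Big(sm_k+\frac{d_k}{\sqrt\rho}\Big)\le\frac C{s^2}\big(s\rho+\rho^{-1/2}\big)\le Cs^{-5/3}.
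\end{equation}

If $i\in I_k$ and $j>m_k$, then $\rho/b_i\le1/b_j$. Thus $\Gamma^{(i)}_{jj}/b_i\le s^2(1/b_i+1/b_j)$ for all $i$ and $j$. Since $\partial_jh_i=\partial_ih_j$, it follows from (\ref{energy}) that
\begin{equation}\label{grad}
\sum_i\frac1{b_i}\,\EE\big|(\Gamma^{(i)})^{1/2}\nabla h_i(X)\big|^2\le2\mathcal E .
\end{equation}
Apply Lemma \ref{lem_dir} to $h_i$ with the matrix $\Gamma^{(i)}$, and sum over $i$. By the Cauchy--Schwarz inequality, (\ref{energy}) and (\ref{grad}),
$$ |\EE\,\triangle g_s(X)|\le\sum_i|\EE\,\partial_ih_i(X)|\le(1+\sqrt2)\sqrt{\mathcal E}\,\Big(\sum_ib_iJ^{(i)}_{ii}\Big)^{1/2}. $$
The theorem follows from (\ref{weighted}). \hfill$\square$

\medskip\emph{Proof of Theorem \ref{thm_coup}:} Let $B$ be positive-definite, and let $g$ be $1$-Lipschitz for the norm $|B^{1/2}x|$. Then $|B^{-1/2}\nabla g|\le1$ almost everywhere. By the heat equation and Theorem \ref{thm_poinc},
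$$ \EE g(X+sZ)-\EE g(X)=\int_0^su\,\EE\,\triangle g_u(X)\,du\le Cs^{7/6}\sqrt{\tr B}. $$
Kantorovich--Rubinstein duality now gives
$$ \min\EE|B^{1/2}(X'-X)|\le Cs^{7/6}\sqrt{\tr B}, $$
where the minimum runs over all couplings. Replacing $B$ by $B+\varepsilon I$ extends this to all positive semi-definite $B$.

The couplings form a convex, weakly compact set. The expression $\EE|B^{1/2}(X'-X)|$ is affine in the coupling and concave in $B$. It is continuous in each of them, since the marginals are fixed and have finite moments. By Sion's minimax theorem \cite{Si}, a single coupling achieves the bound $Cs^{7/6}$ for all $B\ge0$ of trace one. Take $B=\theta\otimes\theta$. \hfill$\square$

\section{The Maximal Function}\label{sec5}

In this section we deduce Theorem \ref{thm_max}. The norm of $\cM$ is invariant under linear maps, so we assume that $X$ is isotropic. It suffices to treat Schwartz functions $f$ and, by interpolation with $L^\infty$, exponents $p<2$. Write
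$$ \cA_rf(x)=\EE f(x+rX),\qquad G_rf(x)=\EE f(x+rZ),\qquad\hat\mu(\xi)=\EE e^{i\langle\xi,X\rangle}. $$
We use the following estimates, which go back to Bourgain \cite{B1}:
\begin{equation}\label{fourier}
|\hat\mu(\xi)-1|\le|\xi|,\quad|\hat\mu(\xi)|\le\frac C{|\xi|},\quad|(\xi\cdot\nabla)\hat\mu|\le C,\quad|(\xi\cdot\nabla)^N\hat\mu|\le C_N(1+|\xi|)^N.
\end{equation}
Indeed, a one-dimensional marginal of $X$ has a log-concave density $\varphi$ of mean zero and variance one. Its moments are bounded, and so are the total variations of $\varphi(t)$ and $t\varphi(t)$.

For a Fourier multiplier $a$, let $\|a\|_{(q)}$ be the norm of the corresponding operator on $L^q(\RR^n)$. This norm is invariant under dilations.

\begin{lemma}\label{lem_gain}
For $0<s\le1$ and $1<q\le2$,
$$ \big\|\hat\mu(\xi)\big(e^{-s^2|\xi|^2/2}-e^{-s^2|\xi|^2}\big)\big\|_{(q)}\le C_qs^{1/6}. $$
\end{lemma}

\emph{Proof:} Let $(X,X')$ be the coupling from Theorem \ref{thm_coup}. For $h:\RR^n\to\mathbb C^n$ define
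$$ \mathcal Kh(x)=\EE\int_0^1(X'-X)\cdot h\big(x+X+u(X'-X)\big)\,du . $$
For every fixed $\theta\in\mathbb C^n$ we have $\EE|(X'-X)\cdot\theta|\le Cs^{7/6}|\theta|$. By Fubini's theorem, $\mathcal K$ maps $L^1(\ell_2^n)$ to $L^1$ with norm at most $Cs^{7/6}$. The same estimate bounds the Euclidean norm of the symbol of $\mathcal K$, and hence its norm from $L^2(\ell_2^n)$ to $L^2$. By interpolation, the bound holds for $1\le q\le2$.

The operator in the lemma takes $f$ to $-\mathcal K(\nabla G_sf)$. Moreover, $s\nabla G_sf(x)=\EE Zf(x+sZ)$. Testing against a unit vector and using H\"older's inequality, we find that
$$ s|\nabla G_sf|\le C_q\,(G_s|f|^q)^{1/q}. $$
Therefore $\|\,|\nabla G_sf|\,\|_q\le C_q\|f\|_q/s$, and the lemma follows. \hfill$\square$

\begin{lemma}\label{lem_block}
For $16/11<p<2$ we have $\big\|\sup_{1\le r\le2}|\cA_rf|\big\|_p\le C_p\|f\|_p$.
\end{lemma}

\emph{Proof:} Put $s_j=2^{-j/2}$ and decompose $\hat\mu=\sum_{j\ge0}a_j$. Here $a_0=\hat\mu e^{-|\xi|^2/2}$, and for $j\ge1$ the function $a_j$ is the multiplier of Lemma \ref{lem_gain} with $s=s_j$. By that lemma and (\ref{fourier}), for all $j\ge0$,
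$$ \|a_j\|_{(q)}\le C_qs_j^{1/6},\qquad|a_j|\le Cs_j,\qquad|(\xi\cdot\nabla)^Na_j|\le C_Ns_j^{-N}. $$

We decompose once more, in the variable $v=\log r$. Fix an even Schwartz function $\chi$ on $\RR$ whose Fourier transform equals one on $[-1,1]$ and vanishes outside $[-2,2]$. Put $\chi_l(v)=2^l\chi(2^lv)$. Let $\psi_0=\chi_0$, and $\psi_l=\chi_l-\chi_{l-1}$ for $l\ge1$. Define
$$ a_{j,l}(\xi)=\int_\RR a_j(e^{-w}\xi)\,\psi_l(w)\,dw . $$
All moments of $\psi_l$ vanish when $l\ge1$. Hence Taylor's formula gives, for all $l\ge0$,
$$ \|a_{j,l}\|_{(q)}\le C_qs_j^{1/6},\qquad|a_{j,l}|\le C_N\min\{s_j,(2^ls_j)^{-N}\}. $$
Choose $1<q<p$, and define $\alpha\in(0,1)$ by $1/p=(1-\alpha)/q+\alpha/2$. By interpolation,
\begin{equation}\label{interp}
\|a_{j,l}\|_{(p)}\le C_{q,N}\,s_j^{(1-\alpha)/6}\min\{s_j,(2^ls_j)^{-N}\}^\alpha .
\end{equation}

Let $u_{j,l}(v,\cdot)$ be the image of $f$ under the multiplier $a_{j,l}(e^v\xi)$. Then $\cA_{e^v}f=\sum_j\sum_lu_{j,l}(v,\cdot)$ pointwise. As a function of $v$, the term $u_{j,l}$ is unchanged by convolution with $\chi_{l+1}$. H\"older's inequality therefore yields
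$$ \sup_{0\le v\le1}|u_{j,l}(v,x)|^p\le C\,2^l\int_\RR|u_{j,l}(w,x)|^p\frac{dw}{1+w^2}. $$
Integrating in $x$ and summing,
$$ \Big\|\sup_{1\le r\le2}|\cA_rf|\Big\|_p\le C\|f\|_p\sum_{j,l\ge0}2^{l/p}\|a_{j,l}\|_{(p)} . $$
Take $N$ with $N\alpha>1$, and split the sum over $l$ at $2^l=s_j^{-1-1/N}$. From (\ref{interp}),
$$ \sum_l2^{l/p}\|a_{j,l}\|_{(p)}\le C_{p,q,N}\,s_j^\gamma,\qquad\gamma=\frac{1-\alpha}6+\alpha-\frac{1+1/N}p . $$
As $q\to1$ we have $\alpha\to2-2/p$. Letting also $N\to\infty$,
$$ \gamma\longrightarrow\frac{11}6-\frac8{3p}, $$
which is positive precisely when $p>16/11$. We may thus fix $q$ and $N$, depending only on $p$, so that $\gamma>0$. The sum over $j$ then converges. \hfill$\square$

\medskip It remains to combine the dyadic ranges of the radius. This is Carbery's almost-orthogonality argument \cite{Ca}, which we include for the reader's convenience. Put $S_l=G_{2^l}-G_{2^{l+1}}$. Stein's maximal and Littlewood--Paley theorems for symmetric diffusion semigroups \cite{St2} imply that, for $1<q<\infty$,
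\begin{equation}\label{stein}
\Big\|\sup_{r>0}G_r|f|\Big\|_q+\Big\|\Big(\sum_{l\in\mathbb Z}|S_lf|^2\Big)^{1/2}\Big\|_q\le C_q\|f\|_q ,
\end{equation}
with $C_q$ independent of $n$.

\medskip\emph{Proof of Theorem \ref{thm_max}:} Fix $16/11<p_1<p<2$, with $p_1$ depending only on $p$. Let $\Lambda$ be the norm of $\cM$ on $L^p$. It is finite by the Hardy--Littlewood theorem, since the density of $X$ decays exponentially. Define
$$ \mathcal D_lf=\sup_{2^l\le r\le2^{l+1}}|\cA_rf-G_rf|,\qquad\mathcal N_kf=\sup_l\mathcal D_l(S_{l+k}f). $$
For $f\ge0$,
\begin{equation}\label{split}
\cM f\le\sup_rG_rf+\sum_{k\in\mathbb Z}\mathcal N_kf .
\end{equation}

Consider the map $(f_l)\mapsto(\mathcal D_lf_l)$. By Lemma \ref{lem_block}, scaling and (\ref{stein}), its norm on $L^{p_1}(\ell^{p_1})$ is at most $C_p$. By positivity, its norm on $L^p(\ell^\infty)$ is at most $\Lambda+C_p$. Regard the supremum over $r$ as an $L^\infty$ norm of a linear expression, and interpolate with parameter $\sigma=1-p_1/2\in(0,1)$. We obtain the bound $C_p(1+\Lambda)^\sigma$ on $L^q(\ell^2)$, where $1/q=(1-\sigma)/p_1+\sigma/p$. Note that $p_1<q<p$. From (\ref{stein}),
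\begin{equation}\label{Lq}
\|\mathcal N_kf\|_q\le C_p(1+\Lambda)^\sigma\|f\|_q .
\end{equation}

For an $L^2$ bound, put $\omega(\xi)=\min\{|\xi|,|\xi|^{-1}\}$. By (\ref{fourier}), the symbol $a=\hat\mu-e^{-|\xi|^2/2}$ satisfies $|a|\le C\omega$ and $|\xi\cdot\nabla a|\le C$. For a $C^1$ function $u$ on $[1,2]$ and any $\lambda\ge1$,
$$ \sup|u|^2\le\int_1^2\big(2\lambda|u|^2+\lambda^{-1}|u'|^2\big). $$
The symbol of $S_l$ is at most $C\omega(2^l\xi)$. Choosing $\lambda=2^{|k|/2}$ and using Plancherel's theorem,
$$ \|\mathcal N_kf\|_2^2\le C\int\sum_l\big(\lambda\,\omega(2^l\xi)^2+\lambda^{-1}\big)\,\omega(2^{l+k}\xi)^2\,|\hat f(\xi)|^2d\xi\le C2^{-|k|/2}\|f\|_2^2, $$
where the Fourier transform is normalized to be unitary.

Since $q<p<2$, we may interpolate this with (\ref{Lq}). We get
$$ \|\mathcal N_kf\|_p\le C_p(1+\Lambda)^\sigma2^{-c_p|k|}\|f\|_p . $$
Now (\ref{split}) gives $\Lambda\le C_p+C_p(1+\Lambda)^\sigma$. As $\sigma<1$ and $\Lambda<\infty$, this bounds $\Lambda$ in terms of $p$ alone. \hfill$\square$

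\section{An Example: The Cube}\label{sec6}

Suppose that Theorem \ref{thm_coup} holds with exponent $1+\beta$ in place of $7/6$, where $0<\beta<1$. The argument of Section \ref{sec5} then proves (\ref{max}) for
$$ p>\frac{3-2\beta}{2-\beta}. $$
The value $\beta=1/6$ gives $16/11$, and the limit $\beta\to0$ gives $3/2$.

\medskip The cube shows that $\beta$ cannot exceed $1/2$. Let $X$ be uniform in $K=[-\sqrt3,\sqrt3]^n$, and let $X'$ be distributed as $X+sZ$. The squared distance from $X'$ to $K$ is a sum of $n$ independent, identically distributed terms, each of mean at least $cs^3$. For fixed $s$ and large $n$, every coupling therefore satisfies $\EE|X'-X|\ge c\sqrt n\,s^{3/2}$. Averaging over the unit sphere, we find $\theta$ with
$$ \EE|\langle X'-X,\theta\rangle|\ge cs^{3/2}. $$

\begin{remark}{\rm We do not know whether Theorem \ref{thm_coup} holds with exponent $3/2$. This would give (\ref{max}) for $p>4/3$, which is the most that the coupling method can give. The cube itself satisfies (\ref{max}) for all $p>1$, by \cite{B3}, so reaching the full range would require a further idea.}
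\end{remark}

\end{document}
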